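\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}

\def\RR{{\mathbb R}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\fR{{\mathfrak R}}
\def\eps{\varepsilon}
\def\loc{\mathrm{loc}}

\title{Star vector fields on three-manifolds are stable up to finitely many parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For flows without singularities, the star property is equivalent to hyperbolicity and to stability of the recurrent dynamics. The Lorenz attractor breaks both equivalences. In dimension three, the first one has been restored by means of multi-singular hyperbolicity. In this article we restore the second.

We prove that a $C^1$ vector field on a closed three-manifold is a star vector field if and only if it is stable up to finitely many parameters. This means that any two nearby vector fields become topologically equivalent on their chain recurrent sets, once one of them is corrected by an element of a fixed finite-dimensional space. One parameter for each chain recurrent separatrix is enough. As consequences, every singular hyperbolic attractor with $k$ singularities is locally classified by exactly $2k$ continuous moduli, which extends the theorem of Guckenheimer and Williams, and every three-dimensional star flow has a $C^\infty$ model.
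\end{abstract}

\section{Introduction}

The stability conjecture of Palis and Smale asked for a description of the systems whose dynamics survives small perturbations. In the $C^1$ topology the answer is hyperbolicity. A hyperbolic chain recurrent set is stable (see \cite{PS} for flows), and the converse is due to Ma\~n\'e \cite{Ma} and Palis \cite{P} for diffeomorphisms and to Hayashi \cite{H} for flows. The proofs go through the \emph{star property}: all singularities and periodic orbits of all nearby systems are hyperbolic. Gan and Wen \cite{GaW} showed that, in the absence of singularities, this property already implies hyperbolicity. For such flows, then, being star, hyperbolic or stable is the same thing.

The Lorenz attractor is star, but it is neither hyperbolic nor stable. Much work has gone into repairing the link with hyperbolicity. Morales, Pacifico and Pujals \cite{MPP} introduced singular hyperbolicity, and Shi, Gan and Wen \cite{SGW} established it for a large class of generic star flows. Bonatti and da Luz \cite{BdL} showed that an open and dense set of star flows is multi-singular hyperbolic. Bohorquez, da Luz and Jaque \cite{BdLJ} proved this for \emph{every} star flow on a three-manifold.

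Much less is known about the link with stability, which was the reason for introducing star flows. Guckenheimer and Williams \cite{GW} found that the geometric Lorenz attractor misses stability by exactly two parameters; see also \cite{ABS,Ra,Wi}, and \cite{BBP} for a family of attractors with an annular cross-section. These works deal with explicit models, in which a stable foliation reduces the problem to the kneading theory of a one-dimensional map. A general three-dimensional star flow can have any number of singularities, and classes that are neither attractors nor repellers. It can even have singularities of different indices in one class \cite{BaMo}, and then this reduction is not available. The classical proof of stability by shadowing is not available either, because shadowing fails \cite{K,WW}. This leaves the following question.

\vskip 2mm
\emph{Question. Is there a form of stability that characterizes star flows?}
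\vskip 2mm

We write $\fR(X)$ for the chain recurrent set of $X$. A \emph{separatrix} is a regular orbit in a one-dimensional stable or unstable manifold of a singularity.

\begin{defi}
A $C^1$ vector field $X$ is \emph{stable up to $N$ parameters} if there are an $N$-dimensional space $\cV$ of $C^\infty$ vector fields and a $C^1$ neighborhood $\cU$ of $X$ with the following property. For all $Y,Z\in\cU$ there is $V\in\cV$ such that $Y|_{\fR(Y)}$ and $(Z+V)|_{\fR(Z+V)}$ are topologically equivalent.
\end{defi}

For $N=0$ this is the usual stability of the chain recurrent set. Taking $Z=X$, the family $X+\cV$ displays all the recurrent dynamics that occur near $X$. Taking $Y=X$, every perturbation of $X$ can be undone by adjusting $N$ numbers. Our main result answers the question in dimension three.

\begin{theorem}\label{T1}
A $C^1$ vector field $X$ on a closed three-manifold is a star vector field if and only if it is stable up to finitely many parameters.

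In that case one can take for $N$ the number of separatrices contained in $\fR(X)$. Moreover, $V$ tends to $0$ and the equivalence tends to the identity as $Y,Z\to X$.
\end{theorem}

No genericity, transitivity or extra smoothness is assumed. The equivalences are defined on the chain recurrent sets, and we make no claim about the wandering orbits. Together with the dichotomy of Crovisier and Yang \cite{CY}, Theorem~\ref{T1} shows that every three-dimensional vector field is a $C^1$ limit of fields that have a homoclinic tangency or are stable up to finitely many parameters.

For attractors the parameters form a complete invariant, and their number is optimal.

\begin{theorem}\label{T2}
Let $\Lambda$ be a singular hyperbolic attractor with $k$ singularities of a $C^1$ vector field $X$ on a closed three-manifold. Let $\Lambda_Y$ be the maximal invariant set of $Y$ in a trapping region of $\Lambda$. There are $\eps>0$, a $C^1$ neighborhood $\cU$ of $X$ and a continuous map $\kappa\colon\cU\to\RR^{2k}$ such that:
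\begin{itemize}
\item for $Y,Z\in\cU$, the flows $Y|_{\Lambda_Y}$ and $Z|_{\Lambda_Z}$ are equivalent by a homeomorphism $\eps$-close to the identity if and only if $\kappa(Y)=\kappa(Z)$;
\item there are $C^\infty$ fields $V_1,\dots,V_{2k}$ with $\kappa(X+\sum a_iV_i)=a$ for all small $a\in\RR^{2k}$.
\end{itemize}
\end{theorem}

By \cite{MPP} this applies, up to reversing time, to every robustly transitive set with singularities in dimension three. The last result reduces the topological study of $C^1$ star flows to smooth finite-dimensional families.

\begin{theorem}\label{T3}
On a closed three-manifold there are countably many finite-dimensional affine spaces of $C^\infty$ vector fields such that every $C^1$ star vector field is equivalent, on the chain recurrent sets, to a star vector field in one of these spaces.
\end{theorem}

The proof writes the passage near a singularity in the cross form of Shilnikov \cite{Sh}, and extends it by fictitious passages that leave the singularity on the wrong side. For the extended system, shadowing holds. We then choose the parameters so that separatrices are shadowed by separatrices, and show that this forces every shadowing orbit to be a true orbit. The last step is an order argument in the spirit of kneading theory \cite{MT,GW}, carried out without a quotient map and in both directions of time. The use of finitely many correcting terms is borrowed from KAM theory \cite{Mo}. For piecewise expanding unimodal maps, the finite codimension of topological classes is studied in \cite{BS}.

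Section~\ref{S2} collects the definitions and the results that we quote. Section~\ref{S3} proves a stability theorem for multi-singular hyperbolic sets, Theorem~\ref{T4}. Section~\ref{S4} deduces Theorems~\ref{T1}, \ref{T2} and~\ref{T3}.

\section{Basic definitions and preliminaries}\label{S2}

From now on $M$ is a closed Riemannian three-manifold and vector fields carry the $C^1$ topology. We denote by $\varphi^t$ the flow of $X$ and by $\psi^t$ its linear Poincar\'e flow, which acts on the normal bundle $TM/\RR X$ over the regular points. A \emph{topological equivalence} between compact invariant sets of two flows is a homeomorphism that sends oriented orbits onto oriented orbits. An \emph{attractor} is a transitive attracting set.

We use the following facts from Conley theory \cite{Co}.
\begin{itemize}
\item The set $\fR(X)$ depends upper semicontinuously on $X$. A chain recurrence class that comes close enough to a given class lies in a prescribed neighborhood of it.
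\item The flow restricted to a class is chain transitive. An equivalence between compact invariant sets preserves the chain recurrent sets of the restricted flows.
\item There is a smooth function $L\colon M\to\RR$ such that $dL(X)<0$ outside $\fR(X)$ and $L(\fR(X))$ is nowhere dense (see \cite{FP} for smoothness).
\end{itemize}

The next definition is the one of \cite{CdLYZ}, written for sets of saddle type in dimension three.

\begin{defi}
A compact invariant set $\Lambda$ is \emph{multi-singular hyperbolic} if the following hold.
\begin{itemize}
\item[(H1)] Its singularities split into two sets $S^u$ and $S^s$. Each $\sigma\in S^u$ has real eigenvalues $\lambda^{ss}<\lambda^s<0<-\lambda^s<\lambda^u$ and satisfies $W^{ss}(\sigma)\cap\Lambda=\{\sigma\}$. Each $\sigma\in S^s$ has these properties for $-X$.
\item[(H2)] Over the regular points of $\Lambda$, the flow $\psi^t$ has a dominated splitting $N^s\oplus N^u$ into line bundles.
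\item[(H3)] For every neighborhood $O$ of the singularities there are $C,c>0$ such that
$$\|\psi^t|_{N^s(x)}\|\le Ce^{-ct},\qquad \|\psi^{-t}|_{N^u(\varphi^t x)}\|\le Ce^{-ct}$$
whenever $t\ge0$ and $x,\varphi^t x\in\Lambda\setminus O$.
\end{itemize}
\end{defi}

It suffices to check (H3) for one isolating neighborhood of the singularities. Indeed, a point outside $O$ leaves that neighborhood in bounded time, either in the future or in the past.

\begin{prop}\label{p.star}
If $X$ is a star vector field, then $\fR(X)$ is the disjoint union of a multi-singular hyperbolic set and finitely many hyperbolic singularities and periodic orbits.
\end{prop}

\begin{proof}
Let $C$ be a class that is not a singularity, a periodic sink or a periodic source. It satisfies (H1) by \cite{SGW}, and (H2), (H3) by \cite[Theorem 1]{BdLJ}. That theorem uses the definition of \cite{BdL}, whose reparametrizing cocycles are bounded on segments with both ends outside $O$; see also \cite{CdLYZ}. By \cite[Theorem B]{CdLYZ}, the maximal invariant set in some neighborhood of $C$ is multi-singular hyperbolic. It contains every class that comes close to $C$. The classes that we excluded are isolated in $\fR(X)$. The result follows by compactness.
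\end{proof}

\section{Multi-singular hyperbolicity and stability}\label{S3}

This section is devoted to the following result.

\begin{theorem}\label{T4}
Let $\Lambda$ be a multi-singular hyperbolic set of $X$ that is open and closed in $\fR(X)$, and let $N$ be the number of separatrices it contains. There are linearly independent $C^\infty$ fields $V_1,\dots,V_N$, and compact $W$-invariant sets $\Lambda_W$ defined for $W$ near $X$, with the following properties.
\begin{itemize}
\item The set $\Lambda_W$ lies in a neighborhood of $\Lambda$ that can be prescribed in advance. It contains every $W$-orbit that stays in a certain smaller neighborhood.
\item For all $Y,Z$ close to $X$ there is $a\in\RR^N$ such that $Y|_{\Lambda_Y}$ is equivalent to $Z_a|_{\Lambda_{Z_a}}$, where $Z_a=Z+\sum a_iV_i$. As $Y,Z\to X$, the parameter $a$ tends to $0$ and the equivalence tends to the identity.
\end{itemize}
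\end{theorem}

Below, $W$ is any vector field close to $X$. A quantity is $o(1)$ if it tends to $0$, uniformly over all orbits, as the fields involved tend to $X$. Cross-sections carry coordinates $(u,s)$, unstable and stable. Reversing time exchanges $u$ with $s$ and $S^u$ with $S^s$. \emph{Every definition and statement is understood together with its image under this symmetry.}

\subsection{Passing near a singularity}

Let $\sigma\in S^u$. Take a chart in which $DX(\sigma)=\mathrm{diag}(\lambda^u,\lambda^{ss},\lambda^s)$. Dilate it so that $X$ is $C^1$-close to its linear part on the cube $B_\sigma=[-2,2]^3$. Let $O$ be the union, over all singularities of $\Lambda$, of the cubes $(-\frac12,\frac12)^3$.

On $B_\sigma$ there are two cone fields, valid for all $W$. The strong stable cone, around the $x_2$-axis, is contracted into itself in the past, and its vectors are expanded in the past. The center-unstable cone, around the $x_1x_3$-plane, is contracted into itself in the future, and the area of its planes is expanded. The nested images of these cones define an invariant line field $E^{ss}$ tangent to $W^s_\loc(\sigma)$, and an invariant plane field $F\ni X$ along $W^u_\loc(\sigma)$. Comparing exponents, (H2) forces
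$$N^s=TW^s(\sigma)/\RR X\ \text{ on }\Lambda\cap W^s_\loc(\sigma),\qquad N^u=F/\RR X\ \text{ on }\Lambda\cap W^u_\loc(\sigma).$$

By (H1), the orbits of $\Lambda\cap W^s(\sigma)$ approach $\sigma$ uniformly tangent to the $x_3$-axis. After a further dilation they cross the planes $x_3=\pm1$ at points with $|x_2|<\frac12$. On each of these planes take $C^1$ coordinates $(u,s)$ such that $u=0$ and $s=x_2$ on $W^s_\loc(\sigma)$, and such that $\partial_u$ represents $N^u$ on $\Lambda\cap\{u=0\}$. To get the last property, extend the slope of $N^u$ to a continuous function $n(s)$ and replace $s$ by $s-\int_s^{s+u}n$. The two rectangles $\{|u|\le u_0,\ |s|\le1\}$ are the \emph{wide gates} of $\sigma$.

Each plane $x_1=\pm1$ meets a local separatrix at one point, called the \emph{tip}. Take affine coordinates $(u,s)$ on the plane, centered at the tip, with $\partial_u\in F$. If the separatrix lies in $\Lambda$, let $\partial_s$ represent $N^s$. The two squares $\{|u|,|s|\le3\delta\}$ are the \emph{narrow gates}.

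For a field $W$ we adjust these coordinates by maps that are $C^1$-close to the identity, so that the local stable manifold of $\sigma_W$ is still $\{u=0\}$ and the tips are still at the origin. A \emph{passage} is a segment of $W$-orbit in $B_\sigma$ from a point $(u,s)$ of a wide gate to a point $(u',s')$ of a narrow gate. Its \emph{offset} is $|u'|$.

\begin{lemm}\label{l.passage}
Given $\eta>0$, the following holds for a suitable $u_0$, all small $\delta$ and all $W$ near $X$. For each wide gate and each narrow gate of $\sigma$ there is a sign $e$ such that the passages between them are exactly those given by
\begin{equation}\label{e.cross}
u=f(s,u'),\qquad s'=g(s,u')
\end{equation}
with $|s|\le1$ and $0<eu'\le3\delta$. Moreover:
\begin{itemize}
\item $f$ and $g$ are $\eta$-Lipschitz in each variable, tend to $0$ with $u'$, and depend continuously on $W$ in the uniform topology;
\item $f$ is strictly monotone in $u'$ and $g$ is strictly monotone in $s$, in directions that do not depend on $W$;
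\item changing the wide gate changes $e$, and changing the narrow gate changes the sign of $f$.
\end{itemize}
\end{lemm}

\begin{proof}
The two halves $\pm u>0$ of a wide gate flow to the two planes $x_1=\pm1$. Let $P$ be the holonomy on one half. It tends to the tip as $u\to0$. Write $DP=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ and $J=\det DP$. Let $u\to0$ and $W\to X$, so that the transit time tends to infinity.

The plane spanned by $W$ and $\partial_u$ is uniformly transverse to $E^{ss}$. Its image therefore tends to $F$, and its area expansion tends to infinity. Thus $C/A\to0$ and $1/A\to0$.

At the exit, $\partial_s$ is transverse to $F$. Its preimage therefore has norm tending to infinity and direction tending to $E^{ss}$. This direction is tangent to $W^s(\sigma)$ and transverse to $X$. Since $DP^{-1}\partial_s=(-B,A)/J$, we get $B/A\to0$ and $J/A\to0$.

Choose $u_0$ so that these four ratios are smaller than $\eta$, and take $3\delta\le u_0$. Each segment $s=\text{const}$ is expanded onto a graph over $u'$ that starts at the tip. This gives \eqref{e.cross}, with
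$$\partial_{u'}f=1/A,\qquad\partial_sf=-B/A,\qquad\partial_{u'}g=C/A,\qquad\partial_sg=J/A.$$
The signs of $A$ and $J$ are constant by connectedness. Continuity in $W$ holds where $|u'|$ is bounded below, because the transit time is bounded there. Near $u'=0$ it follows from $|f|,|g|\le\eta|u'|$.

Finally, the flow preserves the orientation of planes transverse to the strong stable direction. The frame $(W,\partial_{x_1})$ has opposite orientations on the two wide gates, so they give opposite signs $e$.
\end{proof}

As $u'\to0$, a passage converges to a broken curve made of an orbit going into the singularity and a separatrix. With these limits included, passages depend continuously on $(s,u',W)$ as unparametrized oriented curves.

The endpoints of the passages in a narrow gate, together with the tip, form the \emph{cusp} $\{b_-(u')\le s'\le b_+(u')\}$. The passages with $s=0$ give a curve $s'=c(u')$ in the cusp, the \emph{spine}. The functions $b_\pm$ and $c$ are $\eta$-Lipschitz and vanish at $0$.

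We now extend \eqref{e.cross} to the wrong side of the tip, by setting
$$f(s,u')=0,\qquad g(s,u')=c(u')\qquad\text{for } -3\delta\le eu'\le0 .$$
For $|s|>1$ we use the values at $s=\pm1$. The Lipschitz bounds persist, and so does monotonicity in the weak sense. A solution of \eqref{e.cross} is \emph{real} if $eu'>0$ and \emph{degenerate} otherwise. A degenerate solution falls into the singularity and starts again from the spine. In both cases the point $(u',s')$ lies in the cusp.

For $\sigma\in S^s$, passages go from a narrow gate to a wide gate. They again have the form \eqref{e.cross}, their offset is $|s|$, and the cusp is $\{b_-(s)\le u\le b_+(s)\}$. On these narrow gates we let $\tau_W(u,s)$ be the signed horizontal distance to the cusp. It equals $u-b_+(s)$ to the right of the cusp, $u-b_-(s)$ to the left, and $0$ inside. For both kinds of singularity, the initial point $(u,s)$ of a passage satisfies
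\begin{equation}\label{e.offset}
|u|\le\eta\cdot\text{offset}.
\end{equation}
The \emph{zone} of $\sigma$ is the closure of the union of its passages of offset at most $\delta$ and of the squares $\{|u|,|s|\le\delta\}$ in its narrow gates.

\subsection{Tracks and their followers}

Lemma~\ref{l.steps} below provides constants $K\ge1$ and $\lambda<1$ that do not depend on $\eta$ or $\delta$. We fix $\eta$ small in terms of $K$ and $\lambda$; in particular $2K\eta<1$. The other choices are made in this order, each in terms of the previous ones:
\begin{enumerate}
\item $\delta$, and then a large time $T$;
\item a small neighborhood $U$ of $\Lambda$ and a small radius $\eps_0$;
\item a surface $E$, and then the fields $V_i$;
\item a small $\eps_1$, a much smaller $\eps$, and finally the neighborhood of $X$.
\end{enumerate}
By compactness and the choice of the wide gates, we may assume the following for $\sigma\in S^u$.
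\begin{itemize}
\item The narrow gates of the separatrices that are not in $\Lambda$ are disjoint from $U$. Points of $U$ on a wide gate with $|u|\le3\delta$ have $|s|<\frac23$.
\item Suppose an orbit stays in $B_\sigma$ for a time longer than $T/3$. If it enters at a point of $U$, it crosses a wide gate and then converges to $\sigma_W$ or makes a passage of offset less than $\delta$. If it leaves, it crosses a narrow gate within $\delta/10$ of the tip.
\item A point of $U$ on a narrow gate and outside the cusp is within $\delta/10$ of the tip, and its backward orbit leaves $U$.
\end{itemize}

Take an open set $U_1\supset\Lambda$ whose closure lies in $U$ and meets $\fR(X)$ only in $\Lambda$. Then $dL(X)<0$ on $\partial U_1$. Let $E$ be a finite union of closely spaced levels of $L$ that avoid $\fR(X)$. It is a closed surface, transverse to $W$. If the levels are close enough, every orbit through $\partial U_1$ crosses $E$, inside $U$, shortly before and shortly after. Put
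$$\Lambda_W=\{z\in U_1:\text{ the $W$-orbit of $z$ does not meet }E\}.$$
This compact invariant set has the first property in Theorem~\ref{T4}.

\paragraph{Tracks.}
Fix $Y$ near $X$. The \emph{tracks} of $Y$ are the regular orbits in $\Lambda_Y$ and the continuations $\beta_1,\dots,\beta_N$ of the separatrices contained in $\Lambda$. A separatrix $\beta_i$ that is not in $\Lambda_Y$ has to be stopped. We do this so that separatrices which travel together stop together.

Follow such an unstable separatrix until it first meets $E$, or first crosses a narrow gate of $S^s$ outside the cusp. In the second case, stop it there. In the first case, call the point of $E$ its \emph{exit}. Group the exits into \emph{clusters} by joining any two at distance less than $\eps_1$. A cluster has diameter less than $N\eps_1$. There are two rules.
\begin{itemize}
\item[(a)] Suppose the cluster is within $10N\eps_1$ of the zone of a singularity. Then its members are making a passage of offset less than $\frac32\delta$, or converging to the singularity, or just about to miss its cusp. Stop each member at the narrow gate if it misses the cusp, and at the wide gate of this visit otherwise.
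\item[(b)] In the other case, choose one member. Take the last point of its orbit, at or before its exit, that lies outside $O$. Stop all members on the disc orthogonal to $X$ at that point.
\end{itemize}
Stable separatrices are stopped in the past by the symmetric rules.

\paragraph{Chains.}
Extend $N^s$ and $N^u$ continuously to $U\setminus O$. A \emph{section} is a gate, or a small disc orthogonal to $X$ at a point of $U\setminus O$. On a disc we use the linear coordinates given by unit vectors of $N^u$ and $N^s$, and we only consider points within a fixed multiple of $\eps_0$ of its center. Let $t_0>0$ be smaller than the time needed to travel between a gate and the boundary of its cube.

A \emph{chain} for a track is a sequence of successive points of it, the \emph{marks}, each on a section. They divide the track into \emph{steps}, subject to the following conditions.
\begin{itemize}
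\item Every passage of offset less than $\delta$ is a step, and so is a passage of the track that is adjacent to a stop. Other passages of offset at most $2\delta$ may be used as steps. All these steps are called \emph{singular}.
\item The remaining steps are called \emph{regular}. They last at most $T$. Except for the first and last steps of the chain, they last at least $t_0$.
\item A stop is the last mark. If the track converges to a singularity, the last mark is on the last gate that it crosses. Otherwise the chain is infinite in the future. The same applies in the past.
\end{itemize}
Chains exist by the properties of $T$ and $U$ listed above. A periodic orbit is treated as an orbit parametrized by $\RR$.

\begin{lemm}\label{l.steps}
For every chain and every $W$, the transition of $W$ along the $n$-th step has the form
\begin{equation}\label{e.step}
u_n=f_n(s_n,u_{n+1}),\qquad s_{n+1}=g_n(s_n,u_{n+1}).
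\end{equation}
For singular steps this is the extension of \eqref{e.cross}. For regular steps it is defined when $(s_n,u_{n+1})$ is within $\eps_0$ of its value at the marks. The function $f_n$ is $\eta$-Lipschitz in $s_n$ and monotone in $u_{n+1}$, in a direction independent of $W$. The symmetric statement holds for $g_n$.

There are weights $p_n,q_n\in[1,K]$ such that the difference of any two solutions satisfies
\begin{equation}\label{e.contr}
\max\big(p_n|\Delta u_n|,\,q_{n+1}|\Delta s_{n+1}|\big)\le\lambda\max\big(q_n|\Delta s_n|,\,p_{n+1}|\Delta u_{n+1}|\big).
\end{equation}
\end{lemm}

\begin{proof}
A regular step lasts at most $T$. For small $U$ and $\eps_0$, the derivative of its holonomy is therefore as close as we wish to that of a segment in $\Lambda$. In the axes $N^u,N^s$ the latter is a diagonal matrix $\mathrm{diag}(\pm1/\mu_n,\pm\nu_n)$. By (H3), $\mu_n$ and $\nu_n$ are bounded independently of $\delta$ and $T$. At a mark on a gate, the coordinate axes differ from $N^u,N^s$ by an angle that is small with $\delta$ and $U$. The implicit function theorem then gives \eqref{e.step}, with
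\begin{align*}
|\Delta f_n|&\le\eta|\Delta s_n|+(\mu_n+\eta)|\Delta u_{n+1}|,\\
|\Delta g_n|&\le(\nu_n+\eta)|\Delta s_n|+\eta|\Delta u_{n+1}|.
\end{align*}
Monotonicity follows from the formulas for the derivatives in Lemma~\ref{l.passage}. Singular steps satisfy the same inequalities with $\mu_n=\nu_n=0$.

Any $k$ consecutive regular steps last at least $(k-2)t_0$ and have both ends outside $O$. Fix a large $k_0$. For $k\le k_0$ and small $U$, property (H3) bounds the product of $k$ consecutive $\mu_n$, or of $k$ consecutive $\nu_n$, by $C'e^{-ckt_0}$. Here $C'$ does not depend on $k_0$, $\delta$ or $T$. Cutting into blocks of length $k_0$, we bound these products by $K\theta^k$ for all $k$, with $\theta<1$. Put
$$p_n=\sup_{k\ge0}\theta^{-k}\mu_{n-k}\cdots\mu_{n-1},\qquad q_n=\sup_{k\ge0}\theta^{-k}\nu_n\cdots\nu_{n+k-1}.$$
Then $p_n\mu_n\le\theta p_{n+1}$ and $q_{n+1}\nu_n\le\theta q_n$. This gives \eqref{e.contr} with $\lambda=(1+\theta)/2$, as soon as $\theta+2K\eta\le\lambda$.
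\end{proof}

If a chain has a last mark, we add a boundary condition there:
\begin{itemize}
\item if the track converges to a singularity of $S^s$, the point $(u,s)$ lies on the spine of $W$;
\item if the track is stopped outside a cusp, $\tau_W(u,s)$ equals the value of $\tau_Y$ at the mark;
\item in all other cases, $u$ equals its value at the mark.
\end{itemize}
For a track that converges to a singularity of $S^u$, the third condition reads $u=0$. Each condition expresses $u$ as an $\eta$-Lipschitz function of $s$. We impose the symmetric conditions at a first mark.

Equations \eqref{e.step} and the boundary conditions form a fixed point equation $w=\Phi_W(w)$ for the sequence $w=(u_n,s_n)_n$. By \eqref{e.contr}, $\Phi_W$ contracts the norm $\sup_n\max(p_n|u_n|,q_n|s_n|)$ by the factor $\lambda$. The marks are fixed by $\Phi_Y$, and $\Phi_W-\Phi_Y=o(1)$. Hence there is a unique solution within $\eps_0$ of the marks, and it is $o(1)$-close to them. We call it the \emph{$W$-follower} of the track. We may assume that it is $\eps/3$-close to the marks.

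The follower consists of segments of $W$-orbits and possibly of degenerate solutions. The latter can occur only at passages of offset less than $\eps$, and these are singular steps in every chain. So the follower for one chain provides a solution for any other chain. By uniqueness, \emph{the follower does not depend on the chain}.

We shall compare solutions by means of the next lemma.

\begin{lemm}\label{l.cone}
Consider two solutions of \eqref{e.step} for $0\le k<n$, with $|\Delta s_0|\le\eta|\Delta u_0|$. Then for $0\le k\le n$
\begin{equation}\label{e.cone}
|\Delta s_k|\le K|\Delta u_k|,\qquad|\Delta u_0|\le K\lambda^k|\Delta u_k|.
\end{equation}
Let $\varsigma_k=\pm1$ be the direction of monotonicity of $f_k$. If $\Delta u_k\ne0$, then $\varsigma_k\Delta u_k\Delta u_{k+1}>0$. If $\Delta u_k=0$ and $\Delta u_{k+1}\ne0$, then both solutions are degenerate at step $k$.
\end{lemm}

\begin{proof}
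If $q_k|\Delta s_k|\le p_k|\Delta u_k|$, the maximum on the right of \eqref{e.contr} must equal $p_{k+1}|\Delta u_{k+1}|$. Induction gives \eqref{e.cone}.

Write $\Delta u_k$ as the change of $f_k$ due to $u_{k+1}$ plus the change due to $s_k$. The second term is at most $\eta K|\Delta u_k|$. So if $\Delta u_k\neq0$, the first term has the sign of $\Delta u_k$.

If $\Delta u_k=0$, the two solutions start step $k$ at the same point. This point determines whether they are real, and a real solution is determined by its initial point.
\end{proof}

\subsection{Choosing the parameters}

The $W$-follower of an unstable separatrix $\beta_i$ starts on the spine of a narrow gate. Let $D_i(W)$ be the $u$-coordinate of its initial point. For a stable separatrix, let $D_i(W)$ be the $s$-coordinate of the final point. We say that $W$ \emph{matches} $Y$ if $D(W)=0\in\RR^N$, that is, if all these points are tips.

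For an unstable separatrix in $\Lambda$, consider the piece that starts at the tip and lasts $t_0/3$. Take a flow tube around it that is disjoint from $E$ and whose base is within $\delta/10$ of the tip. In flow-box coordinates over the gate, consider the field $-\chi(u,s)\rho(t)\partial_u$. Here $\rho$ is a bump function of integral one, and $0\le\chi\le1$ is a bump function equal to $1$ near the tip. Let $V_i$ be a $C^\infty$ field supported inside the tube and uniformly close to this one. Stable separatrices are treated symmetrically. The tubes are pairwise disjoint, and the $V_i$ affect neither the passages nor the coordinates on the gates.

\begin{lemm}\label{l.param}
There is $a_0>0$ such that, for all $Y,Z$ close enough to $X$, exactly one $a$ with $|a|\le a_0$ makes $Z_a$ match $Y$. Moreover $a=o(1)$.
\end{lemm}

\begin{proof}
Let $a,a'$ be small and $d=a'-a$. The implied constants below depend only on $K$ and $\lambda$. By variation of constants, the $Z_{a'}$-orbit of a point $z$ of the $i$-th narrow gate continues, after the tube, as the $Z_a$-orbit of
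$$z-d_i\chi(z)\partial_u+O(\eta|d|).$$
A track that comes near this tube has a mark on the gate, and its next step runs through the whole tube. For that step, replacing $Z_a$ by $Z_{a'}$ changes $f_n$ by $d_i\chi+O(\eta|d|)$ and $g_n$ by $O(\eta|d|)$. The tubes of the stable separatrices have the symmetric effect.

Let $w$ be the $Z_a$-follower of a track. We obtain
$$\Phi_{Z_{a'}}(w)=w+v+O(\eta|d|).$$
The only nonzero entries of $v$ are the numbers $d_i\chi$. They sit in the $u$-coordinates on narrow gates of $S^u$ and in the $s$-coordinates on narrow gates of $S^s$. These coordinates enter $\Phi$ only through singular steps and boundary conditions, which are $\eta$-Lipschitz. Therefore
$$\Phi_{Z_{a'}}(w+v)=w+v+O(\eta|d|),$$
and the $Z_{a'}$-follower is $w+v+O(\eta|d|)$.

Since $\chi=1$ near the tips, $D(Z_{a'})-D(Z_a)=d+O(\eta|d|)$. As $\eta$ is small, the map $a\mapsto a-D(Z_a)$ is $\frac12$-Lipschitz on a fixed small ball. Its value at $0$ is $o(1)$, and the lemma follows.
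\end{proof}

\subsection{Followers are true orbits}

We now write $Z$ for a field near $X$ that matches $Y$, and $\hat\gamma$ for the $Z$-follower of a track $\gamma$. The following is the main step.

\begin{prop}\label{p.real}
No follower has a degenerate step.
\end{prop}

\begin{proof}
Consider a passage of a track $\gamma$ near a singularity of $S^u$, with offset less than $\eps$. Give the index $0$ to its endpoint. Let $\beta$ be the track that starts at the tip of this gate. Write $\Delta$ for differences of coordinates between $\gamma$ and $\beta$, and $\hat\Delta$ for those between $\hat\gamma$ and $\hat\beta$. At index $0$, both $\gamma$ and $\hat\gamma$ lie in cusps. Both $\beta$ and $\hat\beta$ are at tips, the latter because $Z$ matches $Y$. So Lemma~\ref{l.cone} applies to both pairs, for as long as $\gamma$ and $\beta$ use the same steps.

\smallskip
\emph{Step 1: how the two tracks part.}
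While $|\Delta u_k|<\eps$, we continue the chains of $\gamma$ and $\beta$ with common steps whenever this is possible, including all marks that are compulsory for either track. Since $\Delta u_0\ne0$, \eqref{e.cone} shows that this ends at some index $n$. We claim that one of the following then holds.
\begin{enumerate}
\item $|\Delta u_n|\ge\eps$.
\item The marks are on a wide gate of $S^u$, and $u_n(\gamma)\,u_n(\beta)\le0$.
\item The marks are on a narrow gate of $S^s$, and at least one is outside the cusp.
\item Both tracks are stopped here, with the boundary condition that fixes $u$.
\end{enumerate}

Suppose that the first three cases fail. On a wide gate of $S^u$, the two marks are then strictly on the same side of $\{u=0\}$, so the orbits go to the same narrow gate. On a narrow gate of $S^s$, both marks are in the cusp, so
$$|\Delta s_n|\le K|\Delta u_n|\le K\eta\,\big(|s_n(\gamma)|+|s_n(\beta)|\big).$$
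As $\Delta u_n\ne0$, the two values of $s_n$ are nonzero and have the same sign. The orbits then go to the same wide gate.

The only remaining obstacle to a common next step is that one track is stopped here by rule (a) or (b). In that case the two orbits remain much closer than $\eps_1$ up to the exit of that track. Under rule (b) this holds because the time is bounded, and under rule (a) by the continuity of passages. Since $E$ is a closed transverse surface, the two orbits first cross it at points less than $\eps_1$ apart. So the other track is also an unstable separatrix, and its exit is in the same cluster. It is stopped on the same section, which is case 4.

\smallskip
\emph{Step 2: the order is weakly preserved.}
We show that $\hat\Delta u_n\,\Delta u_n\ge0$, with strict inequality except possibly in case 2.

In case 1 this holds because followers are $\eps/3$-close to their tracks. In case 4 we have $\hat\Delta u_n=\Delta u_n$.

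In case 3, the value of $\tau_Z$ on each follower equals the value of $\tau_Y$ on its track. Outside the cusp this is the boundary condition, and inside the cusp both values are zero. Now take two distinct points that satisfy $|\Delta s|\le K|\Delta u|$ and are not both in the cusp. Since $b_\pm$ are $\eta$-Lipschitz, $\Delta\tau$ is nonzero and has the sign of $\Delta u$. Applying this to both pairs gives the strict inequality.

In case 2, assume $|\Delta u_n|<\eps$. Each track either ends here or begins a singular step. If it ends, its follower has the same $u_n$. If it begins a singular step, the follower has $u_n$ of the same sign when it is real, and $u_n=0$ when it is degenerate. This gives the weak inequality.

Lemma~\ref{l.cone}, applied to both pairs with the same signs $\varsigma_k$, now yields
\begin{equation}\label{e.weak}
\hat\Delta u_0\,\Delta u_0\ge0 .
\end{equation}

\smallskip
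\emph{Step 3: the order is strictly preserved.}
Call a passage of a track \emph{bad} if its follower is degenerate. Suppose there are bad passages, near singularities of either kind, and let $m>0$ be the supremum of their offsets.

Assume that the passage considered above is bad. Then \eqref{e.weak} gives $\hat\Delta u_0=0$. Let $k\le n$ be the last index with $\hat\Delta u_k=0$. If $k<n$, Lemma~\ref{l.cone} shows that both tracks begin a bad passage at index $k$. If $k=n$, we are in case 2 and both followers have $u_n=0$. Each track then has $u_n=0$ or begins a bad passage.

In either situation \eqref{e.offset} gives $|\Delta u_k|\le2\eta m$. By \eqref{e.cone}, the offset $|\Delta u_0|$ is at most $2K\eta m$. Reversing time gives the same bound for bad passages near $S^s$. Hence $m\le2K\eta m$, a contradiction.
\end{proof}

So the follower of an orbit $\gamma\subset\Lambda_Y$ is a true orbit of $Z$. It is $o(1)$-close to $\gamma$ as an oriented curve. By the boundary conditions and the matching, it converges to a singularity exactly when $\gamma$ does. It cannot cross $E$, since $\gamma$ would then cross $E$ too. Hence $\hat\gamma\subset\Lambda_Z$.

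\begin{lemm}\label{l.onto}
The map $\gamma\mapsto\hat\gamma$ is a bijection between the regular orbits of $\Lambda_Y$ and those of $\Lambda_Z$.
\end{lemm}

\begin{proof}
Exchange the roles of $Y$ and $Z$. As tracks of $Z$, take the regular orbits of $\Lambda_Z$ and the separatrices $\hat\beta_i$, stopped on the same sections as the $\beta_i$. The boundary conditions are symmetric in $Y$ and $Z$. By uniqueness, the $Y$-follower of $\hat\gamma$ is $\gamma$, for every track $\gamma$ of $Y$. In particular $Y$ matches $Z$, and the $\hat\beta_i$ have no bad passage.

The proof of Proposition~\ref{p.real} now applies to the passages of orbits of $\Lambda_Z$. Case 4 does not arise, because these orbits do not cross $E$. So every regular orbit of $\Lambda_Z$ is followed by an orbit of $\Lambda_Y$. By uniqueness again, the two constructions are inverse to each other.
\end{proof}

\begin{lemm}\label{l.small}
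If the offsets of a sequence of passages of orbits of $\Lambda_Y$ tend to $0$, then so do the offsets of their followers.
\end{lemm}

\begin{proof}
Let $m$ be the supremum of all limit values of the offsets of the followers, over all such sequences. Take a sequence of orbits $\gamma_j$ whose passages end at points converging to the tip of an unstable separatrix $\beta$. Then $\beta\subset\Lambda_Y$, because $\Lambda_Y$ is closed. For each index $n$ of the chain of $\beta$ and all large $j$, the orbit $\gamma_j$ shares the first $n$ steps of $\beta$. By \eqref{e.cone}, the offset of $\hat\gamma_j$ is at most $K\lambda^n|\hat\Delta u_n|$.

If the chain of $\beta$ is infinite, these offsets therefore tend to $0$. Otherwise $\beta$ converges to a singularity, and we take for $n$ its last index. At that mark, $\gamma_j$ either ends too or begins a passage whose offset tends to $0$. By \eqref{e.offset}, $\limsup_j|\hat\Delta u_n|\le\eta m$. Stable separatrices are symmetric. Thus $m\le K\eta m$, and $m=0$.
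\end{proof}

\subsection{Proof of Theorem~\ref{T4}}

By Lemma~\ref{l.param} we may assume that $Z$ matches $Y$. It remains to turn the bijection between orbits into a homeomorphism.

On each cube $B_\sigma$ let $Q$ be the quadratic form $\sum\pm x_i^2$, with the signs of the eigenvalues. Put $Q_W(z)=Q(z-\sigma_W)$. Then $dQ_W(W)>0$ on $B_\sigma\setminus\{\sigma_W\}$. Let $0\le\zeta\le1$ be a smooth function supported in $O$ and equal to $1$ near the singularities. For $w$ close to $z$ define
$$\ell(z,w)=\zeta(z)\big(Q_Z(w)-Q_Y(z)\big)+\big(1-\zeta(z)\big)\langle X(z),\exp_z^{-1}w\rangle .$$

Let $z$ and $w$ run over corresponding portions of $\gamma\subset\Lambda_Y$ and $\hat\gamma$. Then $\ell$ strictly decreases as $z$ moves forward, and strictly increases as $w$ moves forward. Where $\zeta=1$ this is the monotonicity of $Q_Y$ and $Q_Z$. Away from the singularities it holds with derivatives bounded away from zero, because the curves are $o(1)$-close. If both orbits converge to a singularity, then $Q_Y$ and $Q_Z$ both tend to $0$.

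Hence the equation $\ell(z,h(z))=0$ defines an increasing homeomorphism $h$ from $\gamma$ onto $\hat\gamma$, both parametrized by $\RR$. The point $h(z)$ depends only on $z$, by uniqueness of followers. Put $h(\sigma_Y)=\sigma_Z$. The map $h$ is $o(1)$-close to the identity. Near the singularities this follows from the continuity of passages, since $Q$ is strictly increasing along broken passages too.

By Lemma~\ref{l.onto}, $h$ maps $\Lambda_Y$ onto $\Lambda_Z$. Suppose $h(z)=h(z')=w$ is regular. The orbits of $z$ and $z'$ both give the $Y$-follower for one chain of the orbit of $w$, so they agree mark by mark. Monotonicity of $\ell(\cdot,w)$ gives $z=z'$. So $h$ is a bijection.

Let $z_j\to z$ in $\Lambda_Y$, with $z$ regular, and let $\gamma$ be the orbit of $z$. Any finite part of a chain for $\gamma$ can be used for the orbit $\gamma_j$ of $z_j$ when $j$ is large. Every limit of the followers $\hat\gamma_j$ therefore solves \eqref{e.step} for $\gamma$. If $\gamma$ converges to a singularity, then $\gamma_j$ either does too or makes there a passage whose offset tends to $0$. By Lemma~\ref{l.small}, the limit satisfies the boundary condition. So the limit is $\hat\gamma$, and $h(z_j)\to h(z)$.

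Finally, let $z_j\to\sigma_Y$. By Lemma~\ref{l.small}, every limit of $h(z_j)$ lies in $W^s_\loc(\sigma_Z)\cup W^u_\loc(\sigma_Z)$. It also satisfies $Q_Z=0$, so it equals $\sigma_Z$.

Thus $h$ is a continuous bijection between compact sets, and it is the required equivalence.\qed

\section{Consequences of Theorem~\ref{T4}}\label{S4}

The ``if'' part of Theorem~\ref{T1} rests on a transversality lemma. Call a singularity \emph{degenerate} if it has the eigenvalue $0$. Call a periodic orbit \emph{degenerate} if its first return map has the eigenvalue $1$.

\begin{lemm}\label{l.trans}
Let $\cV$ be an $N$-dimensional space of $C^\infty$ vector fields. For a $C^1$-dense set of $Z$, no field in $Z+\cV$ has more than $N$ degenerate singularities and periodic orbits in total.
\end{lemm}

\begin{proof}
We work in the space of $C^3$ fields. Suppose that $Z_0+V_0$ has $N+1$ distinct orbits, each singular or periodic. Near the $i$-th one, let $G_i$ be the field $Z+V$ in a chart, or the first return map minus the identity on a small transverse disc. Consider the map
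$$(Z,V,x_0,\dots,x_N)\longmapsto\big(G_i(x_i),DG_i(x_i)\big)_{0\le i\le N}.$$
It is a submersion near the given point. Indeed, perturbations of $Z$ with small disjoint supports change these $1$-jets independently and arbitrarily.

The condition $G_i=0$, $\det DG_i=0$ defines a finite union of submanifolds whose codimension exceeds the dimension of the variable $x_i$. Imposing it for all $i$ gives a codimension larger than the dimension of the variable $(V,x_0,\dots,x_N)$. By the parametric transversality theorem \cite{AR}, the $Z$ that admit a solution in this neighborhood form a meager set. Countably many neighborhoods cover all cases, and the lemma follows from Baire's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $X$ be a star vector field and let $\Lambda$ be given by Proposition~\ref{p.star}. It contains all the separatrices that lie in $\fR(X)$. For $W$ near $X$, upper semicontinuity shows that $\fR(W)$ has two parts. One consists of the continuations of the finitely many remaining orbits. The other is the chain recurrent set of $W|_{\Lambda_W}$. The equivalence of Theorem~\ref{T4} preserves the second part, and it extends to the first in the obvious way. So $X$ is stable up to $N$ parameters, with the stated estimates.

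Conversely, suppose that $X$ is stable up to $N$ parameters, with $\cU$ open, and that $X$ is not star. Some field in $\cU$ has a nonhyperbolic singularity or periodic orbit. We apply Franks' lemma for flows, in the form given in \cite{MSS}. It produces $Y\in\cU$ of one of two kinds. Either $Y$ is linear near a singularity with an eigenvalue on the imaginary axis, or $Y$ has a locally linear return map with a root of unity as an eigenvalue. In both cases $Y$ has uncountably many singular or periodic orbits.

Take $Z\in\cU$ as in Lemma~\ref{l.trans}. Some $Z+V$ with $V\in\cV$ is equivalent to $Y$ on the chain recurrent sets, so it also has uncountably many such orbits. But a nondegenerate singularity is isolated, and a nondegenerate periodic orbit is isolated among those of nearby minimal period. So only countably many of these orbits are nondegenerate. This contradicts the choice of $Z$.
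\end{proof}

The second half of this proof works in every dimension.

\begin{proof}[Proof of Theorem~\ref{T2}]
The attractor $\Lambda$ is open and closed in $\fR(X)$. It is multi-singular hyperbolic with $S^s=\emptyset$ by \cite{MPP} and \cite[Theorem C]{CdLYZ}, and it contains all $2k$ separatrices. Choose $U$ inside the trapping region. For $Y$ near $X$, the set $\Lambda_Y$ of Theorem~\ref{T4} is then the maximal invariant set, and no track is stopped. Let $\kappa(Y)$ be the unique small $a$ for which $X_a$ matches $Y$. Every field matches itself, so $\kappa(X_a)=a$.

Shrink $\cU$ so that the equivalence between $Y$ and $X_{\kappa(Y)}$ is $\eps/2$-close to the identity. If $\kappa(Y)=\kappa(Z)$, composing two such maps gives the required equivalence.

Conversely, an $\eps$-close equivalence between $Y$ and $Z$ gives a $2\eps$-close equivalence $h$ between $Y$ and $X_{\kappa(Z)}$. The orbit $h(\beta_i)$ is the corresponding separatrix. It crosses the sections of a chain for $\beta_i$ in order, within $\eps_0$ of the marks. It converges to a singularity whenever $\beta_i$ does. It is therefore the follower of $\beta_i$. So $X_{\kappa(Z)}$ matches $Y$, and $\kappa(Y)=\kappa(Z)$.

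It remains to prove continuity. Let $Y_j\to Y$ and $\kappa(Y_j)\to a$. Consider sequences of passages of orbits of $\Lambda_{Y_j}$ whose offsets tend to $0$. Let $m$ be the supremum of the limit values of the offsets of their $X_{\kappa(Y_j)}$-followers. We argue as in Lemma~\ref{l.small}, comparing each such orbit with the separatrix of $Y_j$, along the chain of the limiting separatrix $\beta$ of $Y$. If that chain is infinite, the limit offset is $0$. If it is finite, then at its last mark each of the two orbits ends or begins a passage whose offset tends to $0$. This gives $m\le2K\eta m$, so $m=0$.

Now consider the separatrices of $X_{\kappa(Y_j)}$. Along a subsequence, they converge to solutions of \eqref{e.step} for $X_a$ on the chains of the separatrices of $Y$. These solutions start at the tips. Since $m=0$, they also satisfy the final boundary conditions. Hence $X_a$ matches $Y$, and $a=\kappa(Y)$.
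\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
The star vector fields form an open subset of a separable metric space. Cover it by countably many open sets $\cU_j$ given by Theorem~\ref{T1}, with spaces $\cV_j$. Take them so small that the corrected fields $Z+V$ are star. Choose a $C^\infty$ field $Z_j\in\cU_j$. Every $Y\in\cU_j$ is equivalent, on the chain recurrent sets, to a star vector field in $Z_j+\cV_j$.
\end{proof}

\end{document}
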